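# Heat kernel estimates for Markov processes with singular or blowing-up jump measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider purely discontinuous symmetric Markov processes of order $\alpha\in(0,2)$ on doubling metric measure spaces. The jump measure may be singular and its tails may be unbounded, so the parabolic Harnack inequality generally fails. We prove that three properties are equivalent: a Harnack inequality for global solutions, two explicit inequalities for the jump measure, and a sharp heat kernel estimate in terms of boundedly many jumps. Under these conditions, comparable jump measures have comparable heat kernels. As applications, we prove the conjecture of Kassmann, Kim and Kumagai for all non-degenerate symmetric stable processes, and we obtain sharp heat kernel estimates for the nonlocal Neumann problem in every open set with the measure density property.

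## 1. Introduction and main results

Aronson's theorem [Ar] gives Gaussian heat kernel bounds for uniformly elliptic operators in divergence form with measurable coefficients. Chen and Kumagai [CK03] proved its counterpart for jump kernels comparable to $|x-y|^{-d-\alpha}$. Such estimates have since been characterized on metric measure spaces [CKW21, GHH, Mu], and so has the parabolic Harnack inequality [CKW20]. In all these results the jump measure has a density dominated by a stable-like kernel. Two natural families of processes lack this property.

The first consists of processes whose jump kernels blow up at the boundary, such as traces of stable processes and the process of the nonlocal Neumann problem [DRV]. Cho and Kim [CK25] established Hölder regularity under a weighted tail condition. Cho, Kim, Song and Vondraček obtained sharp heat kernel estimates [CKSV25], and then, for the killed processes in $C^{1,\eta}$ open sets, the boundary Harnack principle [CKSV26a] and Dirichlet heat kernel estimates [CKSV26b]. Their kernels have the particular form
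$$J(x,y)\asymp |x-y|^{-d-\alpha}\,\Phi\Big(\frac{|x-y|^2}{\delta_D(x)\delta_D(y)}\Big),$$
up to a truncation at large distances. They identify the unbounded tails, and the resulting failure of the parabolic Harnack inequality, as the obstacle to the usual methods.

The second family consists of processes with singular jump measures. The Harnack inequality already fails for independent one-dimensional stable processes [BC]. For jump measures comparable to the one in this example, Xu [Xu] obtained the sharp lower heat kernel bound, and Kassmann, Kim and Kumagai [KKK] the sharp upper bound; see also [KW]. It is conjectured in [KKK] that a symmetric jump measure comparable to that of *any* non-degenerate stable process yields a comparable heat kernel. As far as we know, only special spectral measures have been treated.

This paper gives one theorem that covers both families. It replaces the parabolic Harnack inequality by a Harnack inequality for global solutions, and characterizes the latter in terms of the jump measure.

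*The number $\alpha\in(0,2)$ is fixed from now on.* Let $M$ be a metric space whose closed balls are compact. We write $|x-y|$ for the distance. Let $m$ be a doubling Radon measure with full support, and put $V(x,r):=m(B(x,r))$. Thus, for some $d_0>0$,
$$V(x,R)\le C(R/r)^{d_0}V(y,r)\qquad\text{if } 0<r\le R,\ |x-y|\le R. \tag{1.1}$$
Let $J$ be a symmetric Borel measure on $M\times M$ that does not charge the diagonal. Define
$$\mathcal E(u,v):=\frac12\iint (u(x)-u(y))(v(x)-v(y))\,J(dx,dy),\qquad J_R(A):=J\{(x,y):x\in A,\ |x-y|\ge R\}.$$
We write $\mathcal E(u):=\mathcal E(u,u)$, and $\mathcal E_A(u)$ for the same integral over $A\times A$. Ellipticity is imposed only in integrated form.

**(P)** There are $\kappa\ge1$ and $C$ such that, for every ball $B=B(x,r)$ and $u\in{\rm Lip}_c(M)$ with mean $u_B$ over $B$,
$$\int_B(u-u_B)^2\,dm\le Cr^\alpha\,\mathcal E_{B(x,\kappa r)}(u).$$

**(T)** There are $\varepsilon\in(0,\alpha]$ and $C$ such that
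$$J_R(B(x,r))\le C(r/R)^\varepsilon\, r^{-\alpha}V(x,r)\qquad\text{for all }x\in M,\ 0<r\le R.$$

For $\varepsilon=\alpha$, (T) is the usual uniform tail bound. Smaller values of $\varepsilon$ allow the blow-up considered in [CKSV25, CKSV26a].

Under (T), $\mathcal E$ is finite on ${\rm Lip}_c(M)$; see (2.4). We assume that it is closable in $L^2(m)$. By Fatou's lemma this is automatic if $J_R\ll m$ for all $R$. The closure $(\mathcal E,\mathcal F)$ is a regular Dirichlet form. Let $X$ be its Hunt process and $(P_t)$ its semigroup. Proposition 3.4 provides a canonical heat kernel $p(t,x,y)$, defined at every point. Consider the following condition.

**(H)** There is $C$ such that
$$p(s,x',y)\le C\,p(t,x,y)\qquad\text{for all } y\in M,\ t>0,\ s\in[t/2,2t],\ |x-x'|\le t^{1/\alpha}.$$

This is a Harnack inequality, without time lag, for the global solutions $P_tf$ with $f\ge0$. For stable-like kernels, such inequalities were studied in [BSV, LW].

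To describe the heat kernel, we average the jump measure at scale $r$:
$$K_r(x,y):=\begin{cases}\big(V(x,r)V(y,r)\big)^{-1/2},&|x-y|<4r,\\[4pt] \dfrac{r^\alpha J(B(x,r)\times B(y,r))}{V(x,r)V(y,r)},&|x-y|\ge4r.\end{cases}$$
Let $K^1_r:=K_r$ and $K_r^{n+1}(x,y):=\int K_r(x,z)K^n_r(z,y)\,m(dz)$. For $N\in\mathbb N$ we introduce two conditions.

**(J1)** There is $C$ such that $K_r^{N+1}\le CK_r^N$ for all $r>0$.

**(J2)** There are $\varepsilon'>0$ and $C$ such that, for $0<\rho\le r\le|x-y|/4$,
$$J(B(x,\rho)\times B(y,r))\le C(\rho/r)^{\varepsilon'}\rho^{-\alpha}V(x,\rho)V(y,r)\,K_r^N(x,y).$$

Condition (J1) says that nothing is gained by making more than $N$ jumps. Condition (J2) limits how much the jumps towards $B(y,r)$ can concentrate on a small ball.

**Theorem 1.1.** *Assume (P) and (T). The following are equivalent.*

(i) *Condition (H) holds.*

(ii) *Conditions (J1) and (J2) hold for some $N$.*

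(iii) *For every sufficiently large $N$,*
$$p(t,x,y)\asymp K^N_{t^{1/\alpha}}(x,y),\qquad t>0,\ x,y\in M. \tag{1.2}$$

*Moreover, (1.2) holds for each $N$ for which (J1) and (J2) hold.*

Conditions (P), (T), (J1), (J2) and closability are unaffected when $J$ is replaced by a comparable measure, and $K_r^N$ changes by a bounded factor. This gives an analogue of Aronson's theorem.

**Corollary 1.2.** *Assume (P), (T) and (H). If $J'$ is symmetric and $C^{-1}J\le J'\le CJ$, then its heat kernel satisfies $p'(t,x,y)\asymp p(t,x,y)$ for all $t>0$ and $x,y\in M$.*

Example 6.2 shows that (H) cannot be omitted, even for Lévy processes on $\mathbb R$.

Our first application is the conjecture of [KKK]. Let $\sigma$ be a probability measure on the unit sphere of $\mathbb R^d$ that is not concentrated on a proper subspace, and let
$$\nu(A):=\int\!\!\int_{\mathbb R}\mathbf 1_A(s\theta)\,\frac{ds}{|s|^{1+\alpha}}\,\sigma(d\theta),\qquad \pi(A):=\frac\alpha2\int\!\!\int_{\mathbb R}\mathbf 1_A(s\theta)\,\frac{ds}{(1+|s|)^{1+\alpha}}\,\sigma(d\theta).$$
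Up to a constant factor, $\nu$ is the Lévy measure of an arbitrary non-degenerate symmetric $\alpha$-stable process.

**Theorem 1.3.** *Let $m$ be Lebesgue measure on $\mathbb R^d$, and let $J$ be a symmetric measure comparable to $dx\,\nu(dy-x)$. Then*
$$p(t,x,y)\asymp t^{-d/\alpha}\,\pi^{*d}\big(B(t^{-1/\alpha}(y-x),1)\big),\qquad t>0,\ x,y\in\mathbb R^d.$$
*In particular, $p$ is comparable to the transition density of the stable process with Lévy measure $\nu$.*

Earlier bounds for general stable densities can be found in [BS, Wa].

Our second application concerns the nonlocal Neumann problem in an open set $D\subset\mathbb R^d$. Up to a constant factor, its jump kernel is (see [Ab])
$$J^D(x,y)=\frac1{|x-y|^{d+\alpha}}+\int_{\overline D^c}\frac{dz}{|x-z|^{d+\alpha}|y-z|^{d+\alpha}\,\widehat\kappa(z)},\qquad \widehat\kappa(z):=\int_D\frac{dv}{|z-v|^{d+\alpha}}.$$
Lipschitz sets were treated in [CKSV25]. In rough sets the blow-up is no longer governed by the distance to the boundary alone. The relevant quantity is
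$$\Lambda_r(x,\ell):=\int_{\{r<|z-x|<\ell\}}\frac{{\rm dist}(z,D)^\alpha}{|z-x|^{d+\alpha}}\,dz.$$

**Theorem 1.4.** *Suppose that $|D\cap B(x,r)|\ge cr^d$ for all $x\in\overline D$ and $0<r<{\rm diam}\,D$. Let $M=\overline D$, let $m$ be Lebesgue measure, and let $J$ have a symmetric density comparable to $J^D$. Then, for $0<t<({\rm diam}\,D)^\alpha$ and $x,y\in\overline D$,*
$$p(t,x,y)\asymp\frac{t}{(t^{1/\alpha}+|x-y|)^{d+\alpha}}\Big(1+\Lambda_{t^{1/\alpha}}(x,|x-y|)+\Lambda_{t^{1/\alpha}}(y,|x-y|)\Big).$$

The paper proceeds as follows. Section 2 contains local estimates. They follow the standard De Giorgi scheme for nonlocal forms (compare [CK25, CKW21, DK, GHH]), with the tails treated as Morrey measures.

In Section 3 we introduce a class of weights and show that the semigroup preserves them up to a constant. This replaces the parabolic Harnack inequality in Section 4, where (1.2) is derived from (J1) and (J2).

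Section 5 proves the converse. A hole-filling argument, in the spirit of Widman, shows that under (H) the heat kernel is itself a weight. We then show that paths with many jumps, or with two jumps in quick succession, can be discarded.

Section 6 contains the applications. For Lévy processes and $N=1$, (J1) is related to the convolution condition of Kaleta and Sztonyk [KS]. Lemma 6.1 shows that $N=d$ works for every stable process.

The constants $c,C$ may change from line to line. They never depend on points, radii or times. We write $f\asymp g$ if $cg\le f\le Cg$, and $aB:=B(x,ar)$ for $B=B(x,r)$.

**List of notations**

- $\tau_B$: the exit time of $X$ from $B$.
- $P_t^B$, $G^B_\lambda$: the semigroup and resolvent of $X$ killed at $\tau_B$; $G_\lambda$: the resolvent of $X$.
- $\mathcal F'$: the functions $f+a$ with $f\in\mathcal F\cap L^\infty$ and $a\in\mathbb R$.
- $\Gamma_f(dx):=\int_{y\in M}(f(x)-f(y))^2J(dx,dy)$.
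- $A_\rho f(x)$: the mean of $f$ over $B(x,\rho)$.

## 2. Local estimates

*In Sections 2–5 we assume (P) and (T).* The exponent $\varepsilon$ may be decreased whenever convenient.

We use the basic theory of [FOT]. Elements of $\mathcal F$ are taken quasi-continuous. The formula for $\mathcal E$ and condition (P) extend to $\mathcal F'$, and the measures $J_R$ charge no polar set. Inequalities involving elements of $\mathcal F'$, or the starting point of $X$, are understood quasi-everywhere. Functions vanish at the cemetery. A *test function on $B$* is a bounded non-negative element of $\mathcal F$ vanishing outside $B$.

Direct expansion gives, for $u,v,\psi\in\mathcal F'$,
$$\mathcal E(\psi v)=\mathcal E(v,\psi^2v)+\frac12\iint v(x)v(y)(\psi(x)-\psi(y))^2J(dx,dy), \tag{2.1}$$
$$\mathcal E(u,v)=-\iint u(x)v(y)\,J(dx,dy)\qquad\text{if } u,v\ge0\text{ and } uv=0. \tag{2.2}$$

### 2.1. Morrey measures

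For a measure $\mu$ charging no polar set, put
$$\|\mu\|_R:=\sup_{x\in M,\ 0<r\le R}\Big(\frac Rr\Big)^\varepsilon\frac{r^\alpha\mu(B(x,r))}{V(x,r)}.$$
Then $\|m\|_R\le R^\alpha$, and (T) reads $\|J_R\|_R\le C$. The definition and a covering argument give
$$\|\mu\|_r\le(r/R)^\varepsilon\|\mu\|_R,\qquad \|\mu\|_R\le C(R/r)^\alpha\|\mu\|_r\qquad(r\le R). \tag{2.3}$$

The *cutoff* for $B(x,r)\subset B(x,r+s)$ is $\psi:=1\wedge\big((r+s-|\cdot-x|)_+/s\big)$. It satisfies $\Gamma_\psi\le\sum_{k\ge0}4^{1-k}J_{2^{-k}s}$. Since $\alpha<2$, (2.3) yields
$$\|\Gamma_\psi\|_s\le C,\qquad\text{and}\qquad\mathcal E(\psi)\le Cr^{-\alpha}V(x,r)\ \text{ if } s=r. \tag{2.4}$$

The next lemma uses the usual telescoping argument; compare [HK].

**Lemma 2.1.** *For $f\in\mathcal F$ and $\rho\le R$,*
$$\int(f-A_\rho f)^2\,d\mu\le C(\rho/R)^\varepsilon\|\mu\|_R\,\mathcal E(f).$$

*Proof.* By (1.1) and (P),
$$|A_{s/2}f(y)-A_sf(y)|^2\le Cs^\alpha V(y,s)^{-1}\Gamma_f(B(y,\kappa s)).$$
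Fubini's theorem and (2.3) give, for $s\le R$,
$$\int|A_{s/2}f-A_sf|^2d\mu\le C\int\frac{s^\alpha\mu(B(z,\kappa s))}{V(z,s)}\,\Gamma_f(dz)\le C(s/R)^\varepsilon\|\mu\|_R\,\mathcal E(f).$$
Summing the square roots over $s=2^{-k}\rho$, $k\ge0$, proves the claim for $f\in{\rm Lip}_c(M)$. A general $f$ is the limit of such functions, both in $\mathcal F$ and quasi-everywhere, so Fatou's lemma applies. $\square$

Let $B=B(x_0,R)$, and let $f\in\mathcal F$ vanish outside $B$. Lemma 2.1, applied to $\mu=m$ at scale $\rho\le R$, and (1.1) give
$$\|f\|_2^2\le C\rho^\alpha\mathcal E(f)+C(R/\rho)^{d_0}m(B)^{-1}\|f\|_1^2.$$
Optimizing in $\rho$, we obtain the Nash inequality
$$\|f\|_2^{2+2\alpha/d_0}\le Cm(B)^{-\alpha/d_0}\big(R^\alpha\mathcal E(f)+\|f\|_2^2\big)\|f\|_1^{2\alpha/d_0}.$$
By [CKS, Theorem 2.1], it implies
$$\|P^B_t\|_{L^1\to L^\infty}\le C(R^\alpha/t)^{d_0/\alpha}\,m(B)^{-1},\qquad 0<t\le R^\alpha. \tag{2.5}$$

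### 2.2. Local boundedness and Hölder continuity

**Lemma 2.2.** *There is $\gamma>0$ with the following property. Let $B=B(x_0,R)$ and $\|\mu\|_R\le L$. Suppose that $u\in\mathcal F'$, $u\le1$, and $\mathcal E(u,\varphi)\le\int\varphi\,d\mu$ for all test functions $\varphi$ on $B$. Then*
$$u\le C(L)\Big(\frac1{m(B)}\int_Bu_+\,dm\Big)^{2\gamma}\qquad\text{on }\tfrac12B.$$

*Proof.* Fix $h\in(0,1]$. For $j\ge0$ let $k_j:=h(1-2^{-j})$ and $B_j:=\frac12(1+2^{-j})B$, and let $\psi_j$ be the cutoff for $B_{j+1}\subset B_j$. Put
$$v_j:=(u-k_j)_+,\qquad f_j:=\psi_jv_j,\qquad E_j:=B_j\cap\{u>k_j\},$$
$$a_j:=\frac1{m(B)}\int f_j\,dm,\qquad Y_j:=\frac{R^\alpha}{m(B)}\sup_{\|\mu'\|_R\le1}\mu'(E_j).$$
Then $a_j\le Y_j\le1$.

By (2.2), $\mathcal E(v_j,\psi_j^2v_j)\le\mathcal E(u,\psi_j^2v_j)$. Since $v_j\le1$, we get from (2.1), (2.3) and (2.4) that
$$\mathcal E(f_j)\le\mu(E_j)+\Gamma_{\psi_j}(E_j)\le C2^{j\alpha}R^{-\alpha}m(B)Y_j.$$

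On $E_{j+1}$ we have $f_j>\Delta_j:=2^{-j-1}h$. On $B$ we have $A_\rho f_j\le c_1(R/\rho)^{d_0}a_j$ for $\rho\le R$. Choose $\rho:=R(2c_1a_j/\Delta_j)^{1/d_0}$. If $0<\rho\le R$, then $f_j-A_\rho f_j\ge\Delta_j/2$ on $E_{j+1}$, and Lemma 2.1 gives
$$Y_{j+1}\le C\Delta_j^{-2}(\rho/R)^\varepsilon2^{j\alpha}Y_j.$$
This also holds if $\rho>R$, because $Y_{j+1}\le Y_j$, and if $\rho=0$, because then $E_{j+1}$ is polar. Hence, with $\delta:=\varepsilon/d_0$ and some $b>0$,
$$Y_{j+1}\le C(2^j/h)^b\,a_j^\delta\,Y_j.$$

In particular, $Y_1\le Ch^{-b}a_0^\delta$ and $Y_{j+1}\le C(2^j/h)^bY_j^{1+\delta}$. The latter recursion forces $Y_j\to0$ if $Y_1\le ch^{b/\delta}$. This condition holds when $h\ge Ca_0^{2\gamma}$, where $2\gamma:=\delta/(b+b/\delta)$, and then $u\le h$ on $\frac12B$. If no such $h\le1$ exists, the claim follows from $u\le1$. $\square$

**Lemma 2.3.** *There is $\theta>0$ with the following property. If $u\in\mathcal F'$, $|u|\le1$, and $|\mathcal E(u,\varphi)|\le R^{-\alpha}\int\varphi\,dm$ for all test functions on $B(x_0,R)$, then*
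$$\operatorname*{ess\,osc}_{B(x_0,r)}u\le C(r/R)^\theta,\qquad 0<r\le R.$$

*Proof.* Write $B_r:=B(x_0,r)$.

**Step 1.** We claim that the following holds for some $\delta\in(0,1/4)$. Let $0\le v\in\mathcal F'$ and $\|\mu\|_\rho\le\delta$. Suppose that $\mathcal E(v,\varphi)\ge-\int\varphi\,d\mu$ for all test functions on $B_{2\kappa\rho}$, and that $v\ge1$ on at least half of $B_\rho$ in measure. Then $v\ge\delta$ on $B_{\rho/2}$.

Let $h:=v+\delta$, and let $\psi$ be the cutoff for $B_{\kappa\rho}\subset B_{2\kappa\rho}$. Apply (2.1) with $(\psi/h,h)$ in place of $(\psi,v)$, and use $(a-b)^2/(ab)\ge\log^2(a/b)$. This gives
$$\mathcal E_{B_{\kappa\rho}}(\log h)\le\mathcal E(\psi)+\delta^{-1}\mu(B_{2\kappa\rho})\le C\rho^{-\alpha}m(B_\rho).$$
By (P), $m(B_\rho\cap\{v<2\delta\})\le Cm(B_\rho)/\log^2(3\delta)$. For small $\delta$, Lemma 2.2 gives $1-v/(2\delta)\le1/2$ on $B_{\rho/2}$, as claimed.

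**Step 2.** Let $b:=1-\delta/2$ and $R_j:=A^{-j}R$, where $A\ge8\kappa$ is large. It suffices to construct nested closed intervals $I_j$ of length $2b^j$ such that $u\in I_j$ on $B_{R_j}$. Take $I_0:=[-1,1]$.

Suppose that $I_0,\dots,I_j$ are given, and put $\rho:=2R_{j+1}$. One of the functions $b^{-j}(u-\min I_j)$ and $b^{-j}(\max I_j-u)$ is at least $1$ on half of $B_\rho$. Call it $v$. Then
$$v_-\le2\sum_{i<j}b^{i-j}\mathbf 1_{M\setminus B_{R_{i+1}}}.$$
Since $B_{2\kappa\rho}\subset B_{R_j/2}$, (2.2) shows that $v_+$ satisfies the inequality of Step 1 with
$$\mu:=b^{-j}R^{-\alpha}m+2\sum_{i<j}b^{i-j}J_{R_{i+1}/2}.$$
By (2.3), $\|\mu\|_\rho\le C\sum_{l\ge1}(2A^{-\varepsilon})^l\le\delta$ for large $A$. Hence $v\ge\delta$ on $B_{R_{j+1}}$, which gives $I_{j+1}$. $\square$

## 3. Weights and exit estimates

In this section we identify a class of functions that are comparable to excessive functions. The class is defined by inequalities without cancellation, so it does not change when $J$ is replaced by a comparable measure.

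**Definition 3.1.** A Borel function $w:M\to[0,\infty)$ is an *$r$-weight* with constant $L\ge1$ if $w(x)\le Lw(x')$ whenever $|x-x'|\le2r$, and
$$\iint_{\{z\in B(x,\rho),\ |z-z'|\ge r\}}w(z')\,J(dz,dz')\le L(\rho/r)^\varepsilon\rho^{-\alpha}V(x,\rho)\,w(x) \tag{3.1}$$
for all $x\in M$ and $0<\rho\le r$.

The $r$-weights with a given constant form a convex cone. By (T), it contains the positive constants if $L$ is large. The constants below may depend on $L$.

**Lemma 3.2.** *Let $w$ be an $r$-weight, $B=B(x_0,r)$ and $\lambda>0$. Suppose that $u\in\mathcal F'$, $0\le u\le w$, and*
$$\mathcal E(u,\varphi)+\lambda\int u\varphi\,dm\le r^{-\alpha}\int w\varphi\,dm$$
*for all test functions on $B$. Then $u\le C(\lambda r^\alpha)^{-\gamma}w$ on $\frac14B$.*

*Proof.* Let $b:=Lw(x_0)$, so that $u\le w\le b$ on $2B$. We may assume $b>0$. Put $v:=(u/b)\wedge1$. The function $(u/b-1)_+$ vanishes on $2B$, so (2.2) gives
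$$\mathcal E(v,\varphi)+\lambda\int v\varphi\,dm\le\int\varphi\,d\mu$$
for all test functions on $B$, where
$$\mu(dz):=\mathbf 1_B(z)\Big(r^{-\alpha}m(dz)+b^{-1}\int_{|z'-z|\ge r}w(z')\,J(dz,dz')\Big).$$
By (3.1), $\|\mu\|_r\le1+L$.

Take $\varphi=\psi^2v$, where $\psi$ is the cutoff for $\frac12B\subset B$. By (2.1) and (2.4),
$$\lambda\int\psi^2v^2\,dm\le\mu(B)+\mathcal E(\psi)\le Cr^{-\alpha}m(B).$$
So the mean of $v$ over $\frac12B$ is at most $C(\lambda r^\alpha)^{-1/2}$. Now apply Lemma 2.2 in $\frac12B$. $\square$

Take $w=1$ and $u=1-\lambda G^B_\lambda1=\mathbb E_\cdot e^{-\lambda\tau_B}$. We obtain, for $B=B(x_0,r)$ and $z\in\frac14B$,
$$\mathbb E_ze^{-\lambda\tau_B}\le C(\lambda r^\alpha)^{-\gamma},\qquad\mathbb P_z(\tau_B\le t)\le C(t/r^\alpha)^\gamma. \tag{3.2}$$
In particular, we can fix $L_0\ge4$ such that
$$\mathbb P_z(\tau_{B(x,L_0r)}>r^\alpha)\ge1/2\qquad\text{for } z\in B(x,r). \tag{3.3}$$

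**Proposition 3.3.** *There is $A=A(L)\ge1$ such that every $r$-weight $w$ has the following properties, for all $\lambda\ge2Ar^{-\alpha}$.*

(i) *Outside a polar set, $P_tw\le Cw$ for all $t\le r^\alpha$. Moreover, $\lambda G_\lambda w\asymp w$.*

(ii) *If $B$ is a ball of radius $r$ and $z\in\frac14B$, then*
$$\mathbb E_z\big[e^{-\lambda\tau_B}w(X_{\tau_B})\big]\le C(\lambda r^\alpha)^{-\gamma}w(z).$$

*Proof.* By considering $w+\delta$ and letting $\delta\downarrow0$, we may assume $\inf w>0$. Let $\lambda_0:=Ar^{-\alpha}$. For $\lambda\ge\lambda_0$ and large $A$, (3.2) gives
$$\lambda G_\lambda w\ge w/(2L). \tag{3.4}$$

Let $0\le f\le w$ be bounded with bounded support. Let $a<\infty$ be the least constant such that $\lambda_0G_{\lambda_0}f\le aw$. If $a\ge A$, then $u:=\lambda_0G_{\lambda_0}f/a$ satisfies the hypotheses of Lemma 3.2 in every ball of radius $r$. Hence $u\le CA^{-\gamma}w$ on $M$. For large $A$, this contradicts the minimality of $a$. Thus $a<A$.

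Letting $f\uparrow w$, we get $\lambda_0G_{\lambda_0}w\le Aw$. The left-hand side is $\lambda_0$-excessive. Together with (3.4), this shows that, outside a polar set,
$$P_tw\le2LAe^{\lambda_0t}w\qquad\text{for all }t\ge0.$$
This and (3.4) prove (i).

For (ii), let $f$ be as above and put
$$u:=\lambda G_\lambda f-\lambda G^B_\lambda f=\mathbb E_\cdot\big[e^{-\lambda\tau_B}\lambda G_\lambda f(X_{\tau_B})\big].$$
Then $0\le u\le Cw$, and $\mathcal E(u,\varphi)+\lambda\int u\varphi\,dm=0$ for all test functions on $B$. Apply Lemma 3.2, let $f\uparrow w$, and use (3.4). $\square$

Taking $\lambda=1/h$ in (ii), we obtain
$$\mathbb E_z\big[w(X_{\tau_B});\tau_B\le h\big]\le C(h/r^\alpha)^\gamma w(z),\qquad z\in\tfrac14B,\quad h\le r^\alpha/(2A). \tag{3.5}$$

**Proposition 3.4.** *For every ball $B$, the operator $P_t^B$ has a bounded symmetric kernel $p^B(t,\cdot,\cdot)$ that is continuous on $B\times B$. There is $\eta\in(0,1)$ such that*
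$$p^B(t,x,y)\ge\frac c{V(x,t^{1/\alpha})}\qquad\text{if } |x-y|\le\eta t^{1/\alpha}\text{ and } B\supset B(x,t^{1/\alpha}/\eta). \tag{3.6}$$

*Proof.* Let $B$ have radius $R$, let $t\le R^\alpha$, and put $u:=P_t^Bf$. By (2.5) and the spectral theorem,
$$\|u\|_\infty+t\|\partial_tu\|_\infty\le C(R^\alpha/t)^{d_0/\alpha}m(B)^{-1}\|f\|_1.$$
Since $\mathcal E(u,\varphi)=-\int\varphi\,\partial_tu\,dm$ for test functions on $B$, Lemma 2.3 bounds the local Hölder norms of $u$ by a multiple of $\|f\|_1$. This gives the kernel and its continuity. Larger times follow from the semigroup property.

For (3.6), let $B=B(x,R)$ with $R=t^{1/\alpha}/\eta_1$. Fix $\eta_1$ so small that (3.2) gives $\int p^B(t/2,x,z)\,m(dz)\ge1/2$. The Cauchy–Schwarz inequality yields $p^B(t,x,x)\ge1/(4m(B))$. The Hölder estimate gives
$$|p^B(t,x,x)-p^B(t,x,y)|\le C(|x-y|/R)^\theta\, m(B)^{-1}.$$
Choose $\eta\le\eta_1$ small and use domain monotonicity. $\square$

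We define $p:=\sup_Bp^B$. This kernel is symmetric and satisfies the Chapman–Kolmogorov equation everywhere. It is the transition density of $X$ from every point outside a polar set. Indeed, this follows from quasi-continuity for rational times, and from the Markov property for the others.

We will also use the Ikeda–Watanabe formula. If $U$ is a ball, $F,g\ge0$, and $g=0$ on $\overline U$, then
$$\int_U\mathbb E_z\big[F(\tau_U)g(X_{\tau_U})\big]m(dz)=\int_0^\infty F(s)\iint\mathbb P_z(\tau_U>s)\,g(z')\,J(dz,dz')\,ds. \tag{3.7}$$
To verify it, let $F(s)=e^{-\lambda s}$ and $g\in{\rm Lip}_c(M)$. By [FOT, Theorem 4.3.1], the function $\mathbb E_\cdot[e^{-\lambda\tau_U}g(X_{\tau_U})]$ belongs to $\mathcal F$, equals $g$ outside $U$, and is orthogonal to $G^U_\lambda1$ for the form $\mathcal E+\lambda\langle\cdot,\cdot\rangle$. Hence the left-hand side equals $-\mathcal E(G^U_\lambda1,g)$, and (2.2) applies. The general case follows from a monotone class argument and the uniqueness of Laplace transforms.

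## 4. Two-sided heat kernel estimates

The goal of this section is to deduce (1.2) from (J1) and (J2).

### 4.1. The averaged kernels

Note that (T) gives $K_r(x,y)\le C/V(y,r)$ for all $x,y$.

**Lemma 4.1.** *Let $L\ge1$. For every sufficiently large $k$ there is $C$ such that*
$$K_s(x',y')\le CK_r^k(x,y)\qquad\text{if } r/L\le s\le Lr\text{ and } |x-x'|\vee|y-y'|\le Lr.$$

*Proof.* We first show that, for every large $k$,
$$K_r^k(x,y)\ge c/V(x,r)\qquad\text{if }|x-y|\le10Lr. \tag{4.1}$$
Take a maximal $r/4$-separated set $\{x_i\}$. Keep the boundedly many balls $B_i:=B(x_i,r/4)$ that meet $B(x,11\kappa Lr)$. For a small $\delta>0$, join $B_i$ to $B_j$ if
$$|x_i-x_j|<r\qquad\text{or}\qquad r^\alpha J(B_i\times B_j)\ge\delta V(x,r).$$
In either case $K_r\ge c\delta/V(x,r)$ on $B_i\times B_j$.

Balls in different components of this graph are at distance at least $r/2$. So there is $u\in{\rm Lip}_c(M)$ that equals $1$ on the balls of the component containing $x$, and $0$ on the other retained balls. Then
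$$\mathcal E_{B(x,11\kappa Lr)}(u)\le C\delta r^{-\alpha}V(x,r).$$
If $u(y)=0$, this contradicts (P) on $B(x,11Lr)$ when $\delta$ is small. Hence a path of bounded length connects $x$ to $y$. Each ball is joined to itself, so the path can be lengthened. This proves (4.1), and the lemma for $|x-y|\le10Lr$.

If $|x-y|>10Lr$, Fubini's theorem gives
$$K_s(x',y')\le\frac{Cr^\alpha J(B(x,2Lr)\times B(y,2Lr))}{V(x,r)V(y,r)}\le\frac C{V(x,r)V(y,r)}\int_{B(x,3Lr)}\int_{B(y,3Lr)}K_r\,dm\,dm.$$
Apply (4.1) at both ends. $\square$

Suppose that (J1) holds, and put $q_r:=K_r^N$. Applying Lemma 4.1 to each factor and then using (J1), we get, for every $n\ge1$ and $L\ge1$,
$$K_s^n(x',y')\le Cq_r(x,y)\qquad\text{if } r/L\le s\le Lr\text{ and } |x-x'|\vee|y-y'|\le Lr. \tag{4.2}$$
For $n\ge N$ and large $k$ we also have $q_r\le CK_r^{Nk}\le CK_r^n$. Therefore
$$K_r^n\asymp q_r\qquad\text{for every } n\ge N. \tag{4.3}$$

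### 4.2. The lower bound

**Proposition 4.2.** *There is $A_0$ such that $p(nA_0r^\alpha,x,y)\ge c^nK_r^n(x,y)$ for all $n\ge1$, $r>0$ and $x,y\in M$.*

*Proof.* By the Chapman–Kolmogorov equation, it suffices to treat $n=1$. Let $s:=(2L_0r/\eta)^\alpha$, and define $A_0$ by $A_0r^\alpha=2s+r^\alpha$. If $|x-y|\le2L_0r$, the claim follows from (3.6).

Otherwise let $U:=B(x,L_0r)$ and $U':=B(y,L_0r)$. By the strong Markov property, (3.3) and (3.7),
$$\int_UP_{r^\alpha}\mathbf 1_{U'}\,dm\ge\frac12\int_U\mathbb P_z\big(\tau_U\le r^\alpha,\ X_{\tau_U}\in B(y,r)\big)\,m(dz)\ge\frac{r^\alpha}4J(B(x,r)\times B(y,r)).$$
By (3.6), $p(s,x,\cdot)\ge c/V(x,r)$ on $U$ and $p(s,\cdot,y)\ge c/V(y,r)$ on $U'$. The Chapman–Kolmogorov equation completes the proof. $\square$

### 4.3. The upper bound

**Proposition 4.3.** *If (J1) and (J2) hold, then $p(r^\alpha,x,y)\le Cq_r(x,y)$ for all $r>0$ and $x,y\in M$.*

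*Proof.* We may assume $\varepsilon\le\varepsilon'$. Put $t:=r^\alpha$.

**Step 1.** We show that $q_r(\cdot,y)$ is an $r$-weight, uniformly in $r$ and $y$. Local comparability follows from (4.2). In (3.1), the part with $z'\in B(x,5r)$ is controlled by (4.2) and (T). For the remaining part, use
$$q_r(z',y)\le C\int_{B(z',r)}\frac{q_r(v,y)}{V(v,r)}\,m(dv).$$
By (J2), that part is at most
$$C\int_{|v-x|\ge4r}\frac{J(B(x,\rho)\times B(v,r))}{V(v,r)}\,q_r(v,y)\,m(dv)\le C(\rho/r)^\varepsilon\rho^{-\alpha}V(x,\rho)\,K_r^{2N}(x,y).$$
Now apply (4.3).

**Step 2.** Let $f\ge0$ be bounded with bounded support, and let $\delta>0$. Then
$$w:=\delta+\int q_r(\cdot,y)f(y)\,m(dy)$$
is an $r$-weight whose constant does not depend on $f$ or $\delta$.

For $B=B(x,r)$, (4.2) gives $\mathbf 1_B\le Cm(B)q_r(\cdot,x)$. By symmetry and Proposition 3.3(i),
$$\int_BP_sf\,dm=\int f\,P_s\mathbf 1_B\,dm\le Cm(B)w(x),\qquad s\le t. \tag{4.4}$$

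**Step 3.** Let $a(s)\le\|f\|_\infty/\delta$ be the least constant such that $P_sf\le a(s)w$. Let $0<h<s\le t$ with $h\le t/(2A)$, and put $g:=P_{s-h}f$. For $z\in\frac14B$,
$$P_sf(z)=P_h^Bg(z)+\mathbb E_z[g(X_h);\tau_B\le h].$$
By (2.5) and (4.4), the first term is at most $C(t/h)^{d_0/\alpha}w(z)$. By the strong Markov property, Proposition 3.3(i) and (3.5), the second is at most $C(h/t)^\gamma a(s-h)w(z)$. Since $B$ is arbitrary,
$$a(s)\le c_1(t/h)^{d_0/\alpha}+c_1(h/t)^\gamma\,a(s-h).$$

Choose $b\in(0,1/(2A)]$ with $c_1b^\gamma\le2^{-1-d_0/\alpha}$. Iterate from $s=t$, using $h_j=b2^{-j}t$ for $j\ge1$. The resulting series converges, and the remainder tends to zero because $a$ is bounded. Thus $a(t)\le C$, independently of $f$ and $\delta$.

Letting $\delta\downarrow0$, we get $P_tf\le C\int q_r(\cdot,y)f(y)\,m(dy)$. By continuity and (4.2), $p^{B'}(t,x,y)\le Cq_r(x,y)$ for every ball $B'$ and all $x,y\in B'$. Take the supremum over $B'$. $\square$

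## 5. From the Harnack inequality to finitely many jumps

In the next two propositions we assume (H). Fix $r>0$ and $y\in M$, and put
$$t:=r^\alpha,\qquad w:=p(t,\cdot,y).$$
Averaging (H) over a ball shows that $w$ is finite. By (H) and (3.6),
$$w(x)\asymp w(x')\ \text{ if } |x-x'|\le4r,\qquad P_sw\le Cw\ \text{ if } s\le t,\qquad \mathbf 1_{B(y,r)}\le CV(y,r)w. \tag{5.1}$$

**Proposition 5.1.** *After decreasing $\varepsilon$, the function $w$ is an $r$-weight, uniformly in $r$ and $y$.*

*Proof.* Fix $x$. Let $B:=B(x,r/4)$, $\tau:=\tau_B$ and $f:=w\mathbf 1_{M\setminus B}$, and define
$$g_s(z):=\mathbb E_z[w(X_\tau);\tau\le s].$$
Choose $s_0=c_1t$ with $c_1\le1$ so small that two properties hold. First, $X$ stays within distance less than $r/4$ of its starting point until time $s_0$ with probability at least $1/2$; this is possible by (3.2). Second, $B(z,s_0^{1/\alpha}/\eta)\subset B$ for $z\in\frac14B$.

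Let $s\le s_0$. The strong Markov property and (5.1) give
$$P_sf\le Cg_s\qquad\text{on }B. \tag{5.2}$$
Conversely, if $X_\tau\notin2B$, then $P_{s'}f(X_\tau)\ge cw(X_\tau)$ for all $s'\le s_0$. If $X_\tau\in2B$, then $w(X_\tau)\le Cw(x)$. Hence, by (3.2),
$$g_s\le CP_sf+C(s/t)^\gamma w(x)\qquad\text{on }\tfrac14B. \tag{5.3}$$
In particular, $g_{s_0}\le Cw(x)$ on $\frac14B$.

For $z\in\frac14B$, the Markov property, (3.6), (5.2) and (H) give
$$g_{2s}(z)-g_s(z)=P_s^Bg_s(z)\ge c\,A_{\eta s^{1/\alpha}}(P_sf)(z)\ge c\,P_sf(z).$$
Combining this with (5.3), we obtain
$$(1+c_2)\,g_s\le g_{2s}+C(s/t)^\gamma w(x)\qquad\text{on }\tfrac14B.$$
Iterate along $s=2^{-j}s_0$ and use the monotonicity of $g_s$ in $s$. We find $\gamma'>0$ such that
$$g_s\le C(s/t)^{\gamma'}w(x)\qquad\text{on }\tfrac14B,\quad s\le s_0.$$

Now let $\rho\le c_3r$, with $c_3$ so small that $\rho^\alpha\le s_0$ and $U:=B(x,L_0\rho)\subset\frac14B$. A jump of length at least $r$ from $B(x,\rho)$ lands outside $2B$. Moreover, $\tau_U=\tau$ on the event $\{X_{\tau_U}\notin2B\}$. So (3.3) and (3.7) give
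$$\frac{\rho^\alpha}2\iint_{\{z\in B(x,\rho),\ |z-z'|\ge r\}}w(z')\,J(dz,dz')\le\int_Ug_{\rho^\alpha}\,dm\le C(\rho/r)^{\alpha\gamma'}V(x,\rho)w(x).$$
This is (3.1) for $\rho\le c_3r$. The remaining radii follow by covering. $\square$

**Proposition 5.2.** *There is $N_0$, independent of $r$ and $y$, such that $w\le C_NK_r^N(\cdot,y)$ on $M$ for every $N\ge N_0$.*

*Proof.* Take a maximal $r/8$-separated set $\{x_i\}$ and a Borel partition $\{Q_i\}$ of $M$ with
$$B(x_i,r/16)\subset Q_i\subset B(x_i,r/8).$$
Let $B_i:=B(x_i,r/2)$ and $\tau_i:=\tau_{B_i}$, and define
$$\Pi g(z):=\mathbb E_z\big[e^{-\lambda\tau_i}g(X_{\tau_i})\big],\qquad z\in Q_i.$$
By (H) and Proposition 5.1, $w$ is an $(r/2)$-weight. Proposition 3.3 lets us fix $\lambda=c_1/t$ such that $\Pi w\le w/4$ and $\lambda G_\lambda w\le Cw$.

**Step 1.** Let $W:=\lambda G_\lambda\mathbf 1_{B(y,r)}/V(y,r)$. Then $W\le Cw$ by (5.1). Using (H) for times in $[t,2t]$, we also get $W\ge cw$. The strong Markov property gives
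$$W\le g+\Pi W,\qquad\text{where } g:=\frac1{V(y,r)}\sum_{i:\,|x_i-y|<2r}\mathbf 1_{Q_i}.$$

Write $\Pi=\Pi_1+\Pi_2$, according as $\tau_i\le h$ or $\tau_i>h$. By (3.5), we can fix $h=c_2t\le(r/2)^\alpha$ so that $\Pi_1W\le W/2$. Then $W\le2g+2\Pi_2W$. Iterating,
$$W\le\sum_{k<n}2^{k+1}\Pi_2^kg+2^n\Pi^nW.$$
Since $\Pi^nw\le4^{-n}w$, the last term is at most $C2^{-n}W$. For large $n$ it can be absorbed, and so
$$w\le C_n\sum_{k<n}\Pi_2^kg. \tag{5.4}$$

**Step 2.** Put $k_{ij}:=m(Q_j)\inf_{Q_i\times Q_j}K_r$. We claim that $\Pi_2\mathbf 1_{Q_j}\le Ck_{ij}$ on $Q_i$.

Let $x\in Q_i$ and $x'\in Q_j$. If $|x-x'|<4r$, then $m(Q_j)K_r(x,x')\ge c$, while $\Pi_2\mathbf 1_{Q_j}\le1$. Otherwise, the Markov property at time $h$, (2.5) and (3.7) give, on $Q_i$,
$$\Pi_2\mathbf 1_{Q_j}\le\frac C{m(B_i)}\int_{B_i}\mathbb E_z\big[e^{-\lambda\tau_i};X_{\tau_i}\in Q_j\big]m(dz)\le\frac{CJ(B_i\times Q_j)}{\lambda\, m(B_i)}\le Cm(Q_j)K_r(x,x').$$
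In the last step we used $B_i\subset B(x,r)$ and $Q_j\subset B(x',r)$. This proves the claim.

**Step 3.** Let $S$ be the operator with matrix $(k_{ij})$, acting on non-negative functions that are constant on each $Q_i$. For such a function $\varphi$,
$$\Pi_2\varphi\le CS\varphi,\qquad\varphi\le CS\varphi,\qquad S\varphi\le\int K_r(\cdot,v)\varphi(v)\,m(dv).$$
Thus (5.4) gives $w\le C_nS^ng$ quasi-everywhere. By (5.1), it holds everywhere with a larger constant. Finally, $g\le CK_r(\cdot,y)$, so $S^ng\le CK_r^{n+1}(\cdot,y)$. $\square$

*Proof of Theorem 1.1.* Assume (J1) and (J2) for some $N$. Proposition 4.3 gives the upper bound in (1.2). Proposition 4.2, applied with $n=N$ at scale $(t/(NA_0))^{1/\alpha}$, and (4.2) give the lower bound. This proves the last assertion, and (iii) follows from (4.3).

If (iii) holds, then (J1) holds for large $N$. Hence (4.2) and (1.2) imply (H).

Finally, assume (H). By Propositions 5.2 and 4.2 and by (H), for $N\ge N_0$,
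$$p(r^\alpha,x,y)\le CK_r^N(x,y)\le Cp(NA_0r^\alpha,x,y)\le Cp(r^\alpha,x,y).$$
This gives (J1). If $|x-y|\ge4r$ and $\rho\le r$, every jump from $B(x,\rho)$ to $B(y,r)$ has length at least $r$. So (3.1) for $w=p(r^\alpha,\cdot,y)$, the last inequality in (5.1), and the display above give (J2). $\square$

## 6. Applications

### 6.1. Stable processes with arbitrary spectral measure

The following lemma is a measure version of Carathéodory's argument for eliminating one of $d+1$ vectors in $\mathbb R^d$.

**Lemma 6.1.** *For every $\sigma$, we have $\pi^{*(d+1)}\le(d+1)2^{d(1+\alpha)}\pi^{*d}$ as measures.*

*Proof.* Let $\omega(s):=\frac\alpha2(1+|s|)^{-1-\alpha}$, which is a probability density. Fix unit vectors $\theta_0,\dots,\theta_d$, and choose $a\ne0$ with $\sum_ja_j\theta_j=0$. Partition $\mathbb R^{d+1}$ into Borel sets $\Omega_i$, indexed by the $i$ with $a_i\ne0$, such that
$$|s_i/a_i|=\min_{j:\,a_j\ne0}|s_j/a_j|\qquad\text{on }\Omega_i.$$

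On $\Omega_i$, keep $s_i$ and substitute $s_j':=s_j-a_js_i/a_i$ for $j\ne i$. The Jacobian is $1$, and
$$\sum_js_j\theta_j=\sum_{j\ne i}s_j'\theta_j,\qquad|s_j'|\le2|s_j|.$$
Hence $\omega(s_j)\le2^{1+\alpha}\omega(s_j')$. Integrating out $s_i$, we get, for $f\ge0$,
$$\int_{\Omega_i}f\Big(\sum_js_j\theta_j\Big)\prod_j\omega(s_j)\,ds\le2^{d(1+\alpha)}\int_{\mathbb R^d}f\Big(\sum_{j\ne i}s_j'\theta_j\Big)\prod_{j\ne i}\omega(s_j')\,ds'.$$
Sum over $i$, include all $d+1$ indices on the right, and integrate against $\sigma^{\otimes(d+1)}$. $\square$

*Proof of Theorem 1.3.* It suffices to verify the conditions of Theorem 1.1(ii) for $J=dx\,\nu(dy-x)$. Since $J_R=CR^{-\alpha}m$, closability and (T) hold. By scaling, we need only check the other conditions for $r=1$.

By non-degeneracy, the set of $(\theta_1,\dots,\theta_d)$ with $|\det(\theta_1,\dots,\theta_d)|\ge c_1$ has positive $\sigma^{\otimes d}$-measure for some $c_1>0$. In any such basis, the coordinates of a point of $B(0,L)$ are smaller than $c_2L$ in absolute value. Therefore, for every $L\ge1$,
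$$\big(\pi|_{B(0,c_2L)}\big)^{*d}(dz)\ge c(L)\,dz\qquad\text{on }B(0,L). \tag{6.1}$$
Take $L=2$, and write $u(x+z_1+\dots+z_d)-u(x)$ as a sum of $d$ increments. The Cauchy–Schwarz inequality, translation invariance and $\pi\le C\nu$ then give (P).

Write $K_1(x,y)=k(y-x)$ and $b:=\mathbf 1_{B(0,1)}$. Since $\pi\asymp\nu$ outside the unit ball,
$$c\,\pi*b\le k\le C\,\pi*\mathbf 1_{B(0,5)}.$$
By (6.1), $\mathbf 1_{B(0,L)}\le C(L)\,\pi^{*d}*b$. Lemma 6.1 and $b\le Cb^{*d}$ now give, for every $n\ge1$,
$$k^{*n}\le C\pi^{*n}*\mathbf 1_{B(0,5n)}\le C\pi^{*(n+d)}*b\le C\pi^{*d}*b\le Ck^{*d}. \tag{6.2}$$
Thus (J1) holds with $N=d$, and $k^{*d}\asymp\pi^{*d}*b$.

For $\rho\le1$ and $|x-y|\ge4$, (6.2) with $n=1$ gives
$$J(B(x,\rho)\times B(y,1))\le C\rho^d\,\pi(B(y-x,2))\le C\rho^d\,k^{*d}(y-x).$$
This is (J2) with $\varepsilon'=\alpha$. Finally, $K_r^d(x,y)=r^{-d}k^{*d}((y-x)/r)$, so (1.2) is the asserted estimate. $\square$

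**Example 6.2.** On $\mathbb R$, consider the Lévy measure
$$|z|^{-1-\alpha}dz+\sum_{k\ge1}\ell_k^{-\alpha}(\delta_{\ell_k}+\delta_{-\ell_k}),\qquad\ell_{k+1}\ge2\ell_k>0.$$
It satisfies (P) and (T). Let $p_k(t,x)$ be the density obtained by keeping the first $k$ pairs of atoms. For $t\in\{1,2\}$, we have $p_{k-1}(t,x)\le C_k(1+|x|)^{-1-\alpha}$.

Condition on the jumps of size $\ell_k$. As $\ell_k\to\infty$, we find that $p_k(t,\cdot)\to p_{k-1}(t,\cdot)$ uniformly, and
$$\ell_k^\alpha\,p_k(t,x+\ell_k)\to t\,p_{k-1}(t,x)\qquad\text{for each }x.$$
So the $\ell_k$ can be chosen successively to give
$$\frac{p(2,0,x_k)}{p(1,0,x_k)}\ge c\Big(\frac32\Big)^k,\qquad x_k:=\ell_1+\dots+\ell_k.$$
Hence $J$ and $2J$ have heat kernels that are not comparable.

### 6.2. The nonlocal Neumann problem in rough sets

*Proof of Theorem 1.4.* Put $\delta(z):={\rm dist}(z,D)$ and $\ell:=|x-y|$. The density condition gives $|\partial D|=0$ and (1.1). Condition (P) follows from $J^D\ge\ell^{-d-\alpha}$.

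**Step 1.** We record three properties of $\Lambda$. For $x,x'\in\overline D$ with $|x-x'|\le\rho$ and all $R>0$,
$$\Lambda_\rho(x,R)\le C\log_+\frac R\rho,\qquad1+\Lambda_\rho(x,R)\asymp1+\Lambda_\rho(x',R),\qquad\int_{D\cap B(x,\rho)}\Lambda_0(v,\rho)\,dv\le C\rho^d. \tag{6.3}$$
The first follows from $\delta(z)\le|z-x|$. For the second, the integrands are comparable on $\{2\rho<|z-x|<R/2\}$, and the two remaining shells contribute $O(1)$. The third follows from Fubini's theorem and $\widehat\kappa\le C\delta^{-\alpha}$.

**Step 2.** The density condition gives
$$c(\delta\wedge\ell)^d\,\delta^{-d-\alpha}\le\widehat\kappa\le C\delta^{-\alpha}.$$
So the region $|z-x|<\ell/2$ contributes an amount comparable to $\ell^{-d-\alpha}\Lambda_0(x,\ell/2)$ to $J^D(x,y)$, and similarly near $y$. Elsewhere the integrand is at most $C\ell^{-d}|z-y|^{-d-\alpha}$, which contributes at most $C\ell^{-d-\alpha}$. Thus
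$$J^D(x,y)\asymp\ell^{-d-\alpha}\big(1+\Lambda_0(x,\ell)+\Lambda_0(y,\ell)\big).$$
Averaging and using (6.3), we get, for $\rho\le r\le\ell/4$,
$$J(B(x,\rho)\times B(y,r))\asymp\rho^dr^d\ell^{-d-\alpha}\big(1+\Lambda_\rho(x,\ell)+\Lambda_r(y,\ell)\big). \tag{6.4}$$
In particular, for $r<{\rm diam}\,D$,
$$K_r(x,y)\asymp\frac{r^\alpha}{(r+\ell)^{d+\alpha}}\big(1+\Lambda_r(x,\ell)+\Lambda_r(y,\ell)\big). \tag{6.5}$$

Since $\Lambda_\rho\le\Lambda_r+C\log(r/\rho)$, (6.4) gives (J2) with $N=1$ and $\varepsilon'=\alpha/2$. Summing (6.4) over a cover by balls of radius $R/8$ gives
$$J_R(B(x,\rho))\le C\rho^dR^{-\alpha}\log(R/\rho)\qquad\text{for }\rho\le R/8.$$
Condition (T) follows, the radii $\rho\in(R/8,R]$ being handled by covering.

**Step 3.** It remains to check (J1) with $N=1$. For $r\ge{\rm diam}\,D$ we have $K_r\asymp1/|D|$, and there is nothing to prove.

Let $r<{\rm diam}\,D$ and $|v-x|\le|v-y|$, and put $h:=r+|v-x|$. Then $\ell/2\le|v-y|\le\ell+h$. By (6.3), applied also with $\rho=h$,
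$$1+\Lambda_r(v,|v-y|)+\Lambda_r(y,|v-y|)\le C\big(\log(2h/r)+\Lambda_r(x,\ell)+\Lambda_r(y,\ell)\big).$$
Hence (6.5) gives
$$K_r(x,v)K_r(v,y)\le CK_r(x,y)\,r^\alpha h^{-d-\alpha}\log^2(2h/r).$$
The integral of the right-hand side in $v$ is at most $CK_r(x,y)$. The region $|v-y|<|v-x|$ is symmetric. Thus $K_r^2\le CK_r$, and the result follows from Theorem 1.1 and (6.5). $\square$
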